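\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\e}{\epsilon}
\begin{document}
\title{Uniqueness for a fully nonlinear version of the Yamabe problem
and a Lichnerowicz type inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This note determines all $n$ and $k$ for which solutions of the
$\sigma_k$-Yamabe problem in dimension $n$ are unique. The positive
result is a uniqueness theorem on three-manifolds, obtained from a sharp
Lichnerowicz type inequality for the Einstein tensor. The negative
results cover, when $n\ge 5$, every equation in the class considered by
A.~Li and Y.Y.~Li in \cite{LL1}.

All manifolds are smooth, connected and closed, and $n\ge 3$. For a
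metric $g$ on an $n$-manifold $M$, the Schouten tensor is
$$
A_g=\frac 1{n-2}\Big(Ric_g-\frac{R_g}{2(n-1)}g\Big),
$$
and $\lambda(A_g)$ stands for the eigenvalues of $g^{-1}A_g$.
We write conformal metrics as $g_u=e^{-2u}g$, so that
\begin{equation}
A_{g_u}=A_g+\nabla_g^2u+du\otimes du-\frac 12|du|_g^2\,g.
\label{change}
\end{equation}
As in \cite{LL1}, we consider pairs $(f,\Gamma)$ with the following
properties:
\begin{equation}
\begin{array}{c}
\Gamma\subset\R^n\ \mbox{is an open, convex, symmetric cone},\\
\{\lambda\ |\ \min_i\lambda_i>0\}\subset\Gamma\subset
\{\lambda\ |\ \sum_i\lambda_i>0\},
\end{array}
\label{cone}
\end{equation}
\begin{equation}
\begin{array}{c}
f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)\
\mbox{is symmetric and concave},\quad f|_{\partial\Gamma}=0,\\
f_{\lambda_i}(\lambda)>0\ \mbox{and}\
\lim_{s\to\infty}f(s\lambda)=\infty\ \mbox{for}\ \lambda\in\Gamma.
\end{array}
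\label{f}
\end{equation}
The fully nonlinear Yamabe problem asks for a metric $\hat g$ in the
conformal class $[g]$ with
\begin{equation}
f(\lambda(A_{\hat g}))=1,\quad \lambda(A_{\hat g})\in\Gamma,
\qquad\mbox{on}\ M.
\label{eqf}
\end{equation}
The main examples are $(\sigma_k^{1/k},\Gamma_k)$, where $\sigma_k$ is
the $k$-th elementary symmetric function and
$\Gamma_k=\{\sigma_1>0,\dots,\sigma_k>0\}$. With the abbreviation
$\sigma_k(g)=\sigma_k(\lambda(A_g))$, the problem is then
\begin{equation}
\sigma_k(\hat g)=1,\quad \lambda(A_{\hat g})\in\Gamma_k,
\qquad\mbox{on}\ M.
\label{eqk}
\end{equation}
We call $(M,g)$ {\it non-spherical} if it is not conformally
diffeomorphic to the round $\Sp^n$.

\begin{thm}
For $n\ge 3$ and $1\le k\le n$, the following are equivalent.

{\rm (a)} For every non-spherical $(M,g)$ of dimension $n$, at most one
$\hat g\in[g]$ satisfies (\ref{eqk}).

{\rm (b)} $k=2$, and $n=3$ or $n=4$.
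\label{t1}
\end{thm}

On locally conformally flat manifolds with $\lambda(A_g)\in\Gamma$,
existence and compactness for (\ref{eqf}) were proved by Li and Li
(\cite{LL1} and \cite{LL2}); see also Guan and Wang \cite{GW} for
(\ref{eqk}). On general manifolds, (\ref{eqk}) was solved for $k=2$ by
Chang, Gursky and Yang \cite{CGY}, Ge and Wang \cite{GeW}, and Sheng,
Trudinger and Wang \cite{STW}, for $k>\frac n2$ by Gursky and Viaclovsky
\cite{GV2}, and for $k=\frac n2$ by Li and Nguyen \cite{LN}.

Some cases of Theorem \ref{t1} are known. Statement (a) fails on
$\Sp^1\times\Sp^{n-1}$ for $k=1$, by Schoen \cite{S}, and more generally
for $k<\frac n2$, by Viaclovsky \cite{V1}. For $k=2$ and large $n$ even
compactness fails, by recent work of Deng, Lu and Wei \cite{DLW}. For
$k\ge \frac n2$ the condition $\lambda(A_g)\in\Gamma_k$ forces
$Ric_g>0$ (Guan, Viaclovsky and Wang \cite{GVW}), so the product
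examples are not available. In this range Gursky and Streets \cite{GS}
proved (a) for $(n,k)=(4,2)$. We use the cases $k=1$ and $(n,k)=(4,2)$.
All other cases of Theorem \ref{t1} are contained in Theorems \ref{t2},
\ref{t4} and \ref{t5} below.

\begin{thm}
Let $(M,g)$ be a non-spherical three-manifold with
$\lambda(A_g)\in\Gamma_2$. Then exactly one $\hat g\in[g]$ satisfies
(\ref{eqk}) with $k=2$. Moreover
\begin{equation}
\Vol(g)^{\frac 13}\int_M\sigma_2(g)\,dv_g\le \Vol(\hat g)^{\frac 43},
\label{sob}
\end{equation}
with equality if and only if $g$ is a constant multiple of $\hat g$.
\label{t2}
\end{thm}

\begin{rem}
The existence of $\hat g$ is due to Gursky and Viaclovsky (\cite{GV1}
and \cite{GV2}). By (\ref{sob}), $\hat g$ is the only metric of largest
volume among those in $[g]$ with $\lambda(A)\in\Gamma_2$ and
$\sigma_2\ge 1$. By uniqueness, every conformal diffeomorphism of
$(M,g)$ is an isometry of $\hat g$.
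\end{rem}

Theorem \ref{t2} rests on an eigenvalue estimate. In dimension three let
$$
T_g=\sigma_1(g)\,g-A_g=\frac{R_g}2\,g-Ric_g,\qquad
L_g\phi=\langle T_g,\nabla_g^2\phi\rangle_g .
$$
The tensor $T_g$ is divergence free, so $L_g$ is self-adjoint. If
$\lambda(A_g)\in\Gamma_2$, then $T_g>0$, and we let $\mu_1(g)$ be the
first nonzero eigenvalue of $-L_g$.

\begin{thm}
Let $(M,g)$ be a three-manifold with $R_g>0$ and $\sigma_2(g)\ge s$ for
a constant $s>0$. Then
$$
\mu_1(g)\ge 4s.
$$
Equality holds if and only if $(M,g)$ is a round sphere with
$\sigma_2(g)=s$.
\label{t3}
\end{thm}

\begin{rem}
In dimension four, Gursky and Streets \cite{GS} combine a Poincar\'e
inequality of Andrews with a pointwise lower bound for $T_g$. The bound
which their argument would need in dimension three is
$T_g\ge\frac 83\sigma_2(g)Ric_g^{-1}$, and it fails for metrics
arbitrarily close to the round one. We bound $Ric_g+4T_g$ instead. The
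extra term is controlled, on eigenfunctions, by Bochner's formula and
the hyperbolicity of $\sigma_2$. A similar use of hyperbolicity appears
in the work of Shenfeld and van Handel \cite{SvH} on mixed volumes. The
passage from Theorem \ref{t3} to Theorem \ref{t2} is modeled on the
argument of Bando and Mabuchi \cite{BM} for K\"ahler--Einstein metrics.
\end{rem}

From dimension five on, no choice of $(f,\Gamma)$ gives uniqueness.

\begin{thm}
Let $n\ge 5$, let $(f,\Gamma)$ satisfy (\ref{cone}) and (\ref{f}), and
let $N$ be a positive integer. Every $C^\infty$ neighborhood of the
round metric on $\Sp^n$ contains a non-spherical metric $g$ for which
(\ref{eqf}) has at least $N$ solutions in $[g]$.
\label{t4}
\end{thm}

\begin{thm}
Let $M=\Sp^3$ and $k=3$, or let $M=\Sp^2\times\Sp^2$ and $k\in\{3,4\}$.
Then there is a non-spherical metric $g$ on $M$ for which (\ref{eqk})
has at least two solutions in $[g]$.
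\label{t5}
\end{thm}

\begin{rem}
For $f=\sigma_1$, multiple solutions near the round metric were found by
Ambrosetti and Malchiodi \cite{AM} through a finite dimensional
reduction. We use the same reduction. Since (\ref{eqf}) is in general
not variational, we perturb by a rapidly oscillating tensor, for which
the reduced equation can be computed directly. We do not determine
which pairs $(f,\Gamma)$, other than $(\sigma_k^{1/k},\Gamma_k)$, give
uniqueness in dimensions three and four.
\end{rem}

\medskip

We begin with the proof of Theorem \ref{t3}. We omit the subscript $g$,
view symmetric tensors as endomorphisms, and put $J=\sigma_1(g)=R/4$.
Then $Ric=J+A$ and $T=J-A$. Both are positive definite, because $J>0$
and $|A|^2=J^2-2\sigma_2(g)<J^2$. Let $\mu=\mu_1(g)$ and
$$
-L\phi=\mu\phi,\qquad \int_M\phi=0,\qquad \int_M\phi^2=1.
$$
Integration by parts gives
\begin{equation}
\int_MT(\nabla\phi,\nabla\phi)=\mu.
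\label{a1}
\end{equation}

\noindent{\bf Step 1.}\ We have
\begin{equation}
\int_MRic(\nabla\phi,\nabla\phi)\le\frac{\mu^2}{2s}.
\label{a2}
\end{equation}

On symmetric matrices the quadratic form $Q(B)=(\tr B)^2-|B|^2$ has
exactly one positive direction. Its bilinear form satisfies
$Q(A,B)=\langle T,B\rangle$, and $Q(A)=2\sigma_2(g)\ge 2s$. The reverse
Cauchy--Schwarz inequality gives $\langle T,B\rangle^2\ge Q(A)Q(B)$.
Hence $2sQ(B)\le\langle T,B\rangle^2$ for every $B$, the case $Q(B)<0$
being trivial. By Bochner's formula,
$$
\int_MRic(\nabla\phi,\nabla\phi)=\int_MQ(\nabla^2\phi)
\le\frac 1{2s}\int_M(L\phi)^2=\frac{\mu^2}{2s}.
$$

\noindent{\bf Step 2.}\ We have
\begin{equation}
\int_MRic^{-1}(\nabla\phi,\nabla\phi)\ge\frac 32.
\label{a3}
\end{equation}

This is the inequality of Andrews (see \cite[Appendix B]{CLN}), and we
recall its proof. Solve $\Delta\zeta=\phi$. Since
$|\nabla^2\zeta|^2\ge\frac 13\phi^2$, Bochner's formula gives
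$\int_MRic(\nabla\zeta,\nabla\zeta)\le\frac 23$. Therefore
$$
1=\Big(\int_M\langle\nabla\phi,\nabla\zeta\rangle\Big)^2
\le\frac 23\int_MRic^{-1}(\nabla\phi,\nabla\phi).
$$

\noindent{\bf Step 3.}\ Conclusion.

Let $a,b,c$ be the eigenvalues of $A$ at a point, in any order. On an
eigenvector for $a$, the endomorphism $(Ric+4T)Ric-16\sigma_2(g)$ acts
as multiplication by
\begin{equation}
(5J-3a)(J+a)-16(ab+bc+ca)=(2a-b-c)^2+4(b-c)^2 .
\label{a4}
\end{equation}
Thus $Ric+4T\ge 16s\,Ric^{-1}$, and the difference is positive definite
unless $a=b=c$. With (\ref{a1}), (\ref{a2}) and (\ref{a3}) this yields
$$
24s\le\int_M(Ric+4T)(\nabla\phi,\nabla\phi)\le\frac{\mu^2}{2s}+4\mu .
$$
Equivalently $(\mu-4s)(\mu+12s)\ge 0$, so $\mu\ge 4s$.

Suppose $\mu=4s$. Then $a=b=c$ wherever $\nabla\phi\ne 0$, which is a
dense set by unique continuation. So $g$ has constant curvature $K>0$,
$L=K\Delta$ and $\sigma_2(g)=\frac 34K^2\ge s$. The first nonzero
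eigenvalue of $-\Delta$ is $4s/K\le 3K$. By the theorem of Lichnerowicz
and Obata, $(M,g)$ is a round sphere and $s=\frac 34K^2$. Conversely,
$\mu=3K^2=4s$ for such a sphere. This proves Theorem \ref{t3}.

\medskip

We turn to Theorem \ref{t2}. Call a function $v$ {\it admissible} if
$\lambda(A_{g_v})\in\Gamma_2$. We need two known estimates.

\smallskip

\noindent (E1)\ (Trudinger and Wang \cite{TW}, with $n=3$ and $k=2$.)
If $(M,g)$ is as in Theorem \ref{t2}, there is $C=C(M,g)$ such that
$\max v-\min v\le C$ for every smooth admissible $v$.

\smallskip

\noindent (E2)\ (Viaclovsky \cite{V2}.) Let $v$ be a smooth admissible
solution of $\sigma_2(g^{-1}A_{g_v})=\Psi(x,v)$ with $|v|\le C_0$. Then
$\|v\|_{C^2}$ is bounded in terms of $(M,g)$, $C_0$, and a positive
lower bound and a $C^2$ bound for $\Psi$ on $M\times[-C_0,C_0]$.

\smallskip

Let $\rho=\sigma_2(g)>0$, fix $0<\alpha<1$, and let $C_0^{2,\alpha}$ be
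the space of $C^{2,\alpha}$ functions with $\int_Mv\,dv_g=0$. Let
${\cal S}$ be the set of
$(v,\e,\tau)\in C_0^{2,\alpha}\times\R\times[0,1]$ such that $v$ is
admissible and
\begin{equation}
\sigma_2(g^{-1}A_{g_v})=\e e^{-4v}+\tau\rho .
\label{path}
\end{equation}
Such a $v$ is smooth by elliptic regularity.

\medskip

\noindent{\bf Step 1.}\ ${\cal S}$ is compact. On ${\cal S}$ we have
$\e>0$ if $\tau<1$, and $(v,\e)=(0,0)$ if $\tau=1$.

By (\ref{change}), $A_{g_v}\le A_g$ at a maximum point of $v$, so
$\e e^{-4v}\le(1-\tau)\rho$ there. The opposite inequality holds at a
minimum point. Since $|v|\le C$ by (E1), we obtain
$$
C^{-1}(1-\tau)\le\e\le C(1-\tau).
$$
So the right side of (\ref{path}) lies between positive constants.
Compactness follows from (E2) and the Evans--Krylov and Schauder
estimates. If $\tau=1$, then $\e=0$ and
$\sigma_2(g^{-1}A_{g_v})=\sigma_2(g^{-1}A_g)$. As $\Gamma_2$ is convex,
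this is a linear homogeneous elliptic equation for $v$ without zeroth
order term. The strong maximum principle gives $v=0$.

\medskip

\noindent{\bf Step 2.}\ For each $\tau\in[0,1]$ there is exactly one
$(v,\e)$ with $(v,\e,\tau)\in{\cal S}$, and it depends smoothly on
$\tau$.

The derivative of $A_{g_v}$ in the direction $\phi$ is
$\nabla^2_{g_v}\phi$. After multiplication by $e^{4v}$, the
linearization of (\ref{path}) in $(v,\e)$ is therefore
\begin{equation}
C_0^{2,\alpha}\times\R\to C^\alpha,\qquad
(\phi,c)\mapsto L_{g_v}\phi+4\e\phi-c .
\label{lin}
\end{equation}
This is an isomorphism if $\e=0$. If $\e>0$, it equals
$(L_{g_v}+4\e)(\phi-\frac c{4\e})$. Now
$\sigma_2(g_v)=\e+\tau\rho e^{4v}\ge\e$, and $g_v$ is not a round
sphere. Theorem \ref{t3} gives $\mu_1(g_v)>4\e>0$, so (\ref{lin}) is
again an isomorphism.

By the implicit function theorem, the projection ${\cal S}\to[0,1]$ is a
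local homeomorphism with smooth local inverses. Since ${\cal S}$ is
compact, it is a covering map. The fiber over $\tau=1$ is the single
point $(0,0,1)$, and Step 2 follows.

For $\tau<1$ put $u=v-\frac 14\log\e$. Then (\ref{path}) reads
\begin{equation}
\sigma_2(g^{-1}A_{g_u})=e^{-4u}+\tau\rho,\quad\mbox{that is,}\quad
\sigma_2(g_u)=1+\tau q,\quad q:=\rho e^{4u}.
\label{pathu}
\end{equation}
The points of ${\cal S}$ over $\tau=0$ correspond one-to-one to the
solutions of (\ref{eqk}). So $\hat g$ exists and is unique.

\medskip

\noindent{\bf Step 3.}\ Proof of (\ref{sob}).

For $0\le\tau<1$ let
$$
V=\Vol(g_u),\qquad I=\int_Mq\,dv_{g_u}=\int_M\rho e^u\,dv_g,
$$
$$
\Phi=V^{\frac 13}\int_M\sigma_2(g_u)\,dv_{g_u}=V^{\frac 13}(V+\tau I).
$$
A dot denotes the derivative in $\tau$. By (\ref{pathu}),
$(L_{g_u}+4)\dot u=q$. Hence
$\dot V=-3\int_M\dot u\,dv_{g_u}=-\frac 34I$. By Theorem \ref{t3},
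$L_{g_u}+4$ is negative definite on functions of mean zero with respect
to $g_u$. Splitting $q$ into its mean $I/V$ and the rest, we find
$$
\dot I=\int_Mq\,(L_{g_u}+4)^{-1}q\,dv_{g_u}\le\frac{I^2}{4V},
$$
with equality only if $q$ is constant. It follows that
$$
\frac{\dot\Phi}\Phi=-\frac I{4V}+\frac{\frac 14I+\tau\dot I}{V+\tau I}
=\frac\tau{V+\tau I}\Big(\dot I-\frac{I^2}{4V}\Big)\le 0 .
$$
The right side of (\ref{sob}) is $\Phi(0)$. The quantity $\Phi$ is
invariant under scaling of the metric, and $v\to 0$ as $\tau\to 1$, so
the left side is $\lim_{\tau\to 1}\Phi$. This proves (\ref{sob}).

If equality holds, $\rho e^{4v}$ is constant on $M$ for each
$0<\tau<1$. Letting $\tau\to 1$, we see that $\rho$ is constant. By
uniqueness $g$ is a multiple of $\hat g$. The converse is clear, and
Theorem \ref{t2} is proved.

\medskip

Next comes the proof of Theorem \ref{t4}. There is a unique $t_0>0$ with
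$f(t_0,\dots,t_0)=1$. Replacing $f(\lambda)$ by $f(2t_0\lambda)$ only
rescales the solutions, so we assume $t_0=\frac 12$. A smooth symmetric
function of the eigenvalues is a smooth function of the matrix. With
$B=g^{-1}A_g-\frac 12Id$, Taylor's formula and symmetry give constants
$a_0>0$, $\kappa$ and $\kappa'$ such that
\begin{equation}
{\cal E}(g):=\frac{f(\lambda(A_g))-1}{a_0}
=\tr B-\kappa\tr(B^2)+\kappa'(\tr B)^2+O(|B|^3).
\label{taylor}
\end{equation}
Let $m=2$ if $\kappa\ne 0$ and $m=1$ if $\kappa=0$, and put $d=n-2m$.
Since $n\ge 5$, we have $0<d<n$.

Identify $\Sp^n$ with $\R^n\cup\{\infty\}$. For
$z=(\xi,t)\in\R^n\times(0,\infty)$ let
$$
U_z(x)=\frac{2t}{t^2+|x-\xi|^2},\qquad g^z=U_z^2|dx|^2,\qquad
\phi_z=\nabla_z\log U_z .
$$
Each $g^z$ is a round metric of curvature one. The $n+1$ components of
$\phi_z$ form a basis of ${\cal H}_z=\ker(\Delta_{g^z}+n)$, and their
Hessians are multiples of $g^z$.

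\medskip

\noindent{\bf Step 1.}\ There are $\psi\in C_c^\infty(\R^n)$ and
disjoint closed balls $D_1,\dots,D_N$ in $\R^n\times(0,\infty)$ such
that the gradient of
$$
P(z)=\int_{\R^n}\psi^2U_z^d\,dx
$$
has no zero on $\partial D_j$ and has nonzero degree on $D_j$, for
each $j$.

Let $z_j=(jRe_1,1)$, with $R$ large, and
$P_j(z)=\int U_{z_j}^{n-d}U_z^d\,dx$. Along a line through $z_j$ write
$U_z=e^\varphi U_{z_j}$, and let primes denote derivatives along the
line at $z_j$. The volume $\int e^{n\varphi}\,dv_{g^{z_j}}$ is constant,
so $\int\varphi'=0$ and $\int\varphi''=-n\int(\varphi')^2$. Hence
$$
P_j'=0,\qquad P_j''=d(d-n)\int(\varphi')^2\,dv_{g^{z_j}}<0 .
$$
So $z_j$ is a nondegenerate maximum point of $P_j$. Let $D_j$ be a ball
about $z_j$, with radius independent of $j$ and $R$, which contains no
other critical point of $P_j$. For $z\in D_l$ we have
$U_z^d+|\nabla_zU_z^d|\le CU_{z_l}^d$. The $U_{z_j}$ are translates of
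one function in $L^n(\R^n)$, so $\|P_j\|_{C^1(D_l)}\to 0$ as
$R\to\infty$ for $j\ne l$. We fix $R$ large and take
$\psi=\chi\,(\sum_jU_{z_j}^{n-d})^{1/2}$, where the cutoff
$0\le\chi\le 1$ equals $1$ on a sufficiently large ball.

\medskip

\noindent{\bf Step 2.}\ Reduction to $n+1$ equations.

From now on $z\in D=\bigcup_jD_j$, and all estimates are uniform in $z$.
For $\omega\ge 1$ define the trace-free matrix
$$
h=\omega^{-m}\psi(x)\cos(\omega x_1)\,E,\qquad
E=e_2\otimes e_3+e_3\otimes e_2,
$$
and the smooth metrics $g^{z,\e}=U_z^2(e^{\e h})_{ij}dx^idx^j$ on
$\Sp^n$. Their conformal class does not depend on $z$. Let
${\cal N}(z,\e,u)={\cal E}(e^{-2u}g^{z,\e})$. At $(\e,u)=(0,0)$ we have
${\cal N}=0$ and
$$
\partial_u{\cal N}=\Delta_{g^z}+n,\qquad
\partial_\e{\cal N}=r:=\frac 1{2(n-1)}\,
{\rm div}_{g^z}{\rm div}_{g^z}(U_z^2h).
$$
As $h$ is trace-free, $r$ is orthogonal to ${\cal H}_z$ in $L^2(g^z)$.
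Explicitly,
$$
2(n-1)\,r=U_z^{-n}\sum_{i,j}
\partial_j\big(U_z^{-2}\partial_i(U_z^nh_{ij})\big).
$$
Only $\partial_2$ and $\partial_3$ occur here, so $r=O(\omega^{-m})$.

Fix $\omega$. For small $\e$, the implicit function theorem in
$C^{2,\alpha}(\Sp^n)$ gives $u(z,\e)\perp{\cal H}_z$, smooth in
$(z,\e)$, with $u(z,0)=0$ and ${\cal N}(z,\e,u(z,\e))\in{\cal H}_z$. We
have $u(z,\e)=\e u_1+O(\e^2)$, where $u_1\perp{\cal H}_z$ and
$(\Delta_{g^z}+n)u_1=-r$. Consequently
\begin{equation}
\|u_1\|_{W^{2,2}}\le C\omega^{-m},
\label{u1}
\end{equation}
with $C$ independent of $\omega$. The metric $e^{-2u(z,\e)}g^{z,\e}$
solves (\ref{eqf}) as soon as
$$
Z(z,\e):=\int_{\Sp^n}{\cal N}(z,\e,u(z,\e))\,\phi_z\,dv_{g^z}
\in\R^{n+1}
$$
vanishes.

Let $B=\e B_1+\e^2B_2+O(\e^3)$ be the expansion of $B$ for the metric
$e^{-2\e u_1}g^{z,\e}$. The equation for $u_1$ says that $\tr B_1=0$.
The $\e^2$ term of $u(z,\e)$ contributes to the $\e^2$ term of
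${\cal N}$ a function in the range of $\Delta_{g^z}+n$, which is
orthogonal to ${\cal H}_z$. Hence, by (\ref{taylor}), for fixed
$\omega$,
\begin{equation}
Z(z,\e)=\e^2Z_\omega(z)+O(\e^3),\qquad
Z_\omega=\int_{\Sp^n}\big(\tr B_2-\kappa\tr(B_1^2)\big)\phi_z\,dv_{g^z}.
\label{Z}
\end{equation}

\noindent{\bf Step 3.}\ As $\omega\to\infty$, $Z_\omega$ converges
uniformly on $D$ to a nonzero constant multiple of $\nabla P$.

The terms of highest order in $\omega$ in the curvature of $g^{z,\e}$
are those in which both derivatives fall on factors $\cos(\omega x_1)$.
They can be computed with $U_z$ and $\psi$ frozen. For a function
$p(x_1)$, the Ricci endomorphism of $(e^{\e pE})_{ij}dx^idx^j$ is
$$
-\frac\e2\,p''E-\frac{\e^2}2\,(p')^2\,e_1\otimes e_1 .
$$
Together with (\ref{change}) and (\ref{u1}), this gives
$$
B_1=\frac{\omega^{2-m}}{2(n-2)}\,U_z^{-2}\psi\cos(\omega x_1)\,E
+O(\omega^{1-m})\qquad\mbox{in}\ L^2 .
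$$
For $\tr B_2$ we use the trace of (\ref{change}),
$$
\tr B=e^{2\e u_1}\Big(\sigma_1(g^{z,\e})+\e\Delta_{g^{z,\e}}u_1
-\frac{n-2}2\,\e^2|du_1|^2_{g^{z,\e}}\Big)-\frac n2 .
$$
The terms of order $\e^2$ which contain $u_1$ are bounded by
$$
C\big(|r|+|h|+|\nabla h|+|u_1|+|\nabla u_1|\big)
\big(|u_1|+|\nabla u_1|+|\nabla^2u_1|\big),
$$
which is $O(\omega^{1-2m})$ in $L^1$. Therefore
$$
\tr B_2=-\frac{\omega^{2-2m}}{4(n-1)}\,U_z^{-2}\psi^2\sin^2(\omega x_1)
+O(\omega^{1-2m})\qquad\mbox{in}\ L^1 .
$$
If $m=2$, only $\tr(B_1^2)$ contributes to the limit of $Z_\omega$. If
$m=1$, then $\kappa=0$ and only $\tr B_2$ is present. Since
$dv_{g^z}=U_z^ndx$, the Riemann--Lebesgue lemma gives in both cases
$$
Z_\omega(z)\to-c\int_{\R^n}\psi^2U_z^d\,\phi_z\,dx=-\frac cd\,\nabla P(z),
$$
where $c=\frac\kappa{4(n-2)^2}$ if $m=2$, and $c=\frac 1{8(n-1)}$ if
$m=1$. This proves Step 3.

\medskip

We now fix $\omega$ large and then take $\e>0$ small. By Steps 1 and 3
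and (\ref{Z}), $Z(\cdot,\e)$ has nonzero degree on each $D_j$, and hence
a zero there. The corresponding solution of (\ref{eqf}) is smooth, and
it is within $O(\e)$ of the compact set $\{g^z\ |\ z\in D_j\}$. These
sets are disjoint, so we have $N$ distinct solutions in one conformal
class.

Finally, the $\e$-derivative at $\e=0$ of the component $W_{1213}$ of
the Weyl tensor of $(e^{\e h})_{ij}dx^idx^j$ is, up to sign,
$$
\frac{n-3}{2(n-2)}\,\omega^{2-m}\psi\cos(\omega x_1)+O(\omega^{1-m}).
$$
For large $\omega$ this is not identically zero, so $g^{z,\e}$ is
non-spherical for small $\e>0$. For any fixed $z$ in the half space,
$g^{z,\e}\to g^z$ in $C^\infty$ as $\e\to 0$. Theorem \ref{t4} is
proved.

\medskip

It remains to prove Theorem \ref{t5}. We construct a path of metrics of
constant $\sigma_k$ along which a simple eigenvalue of the linearized
equation changes sign. The metrics fiber over $\Sp^2$, and their
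Schouten tensors are almost zero along the fibers.

Let $\gamma_0$ be the unit metric on $\Sp^2$ and $\theta\in[0,\pi]$ the
polar angle. Functions of $\theta$ are called {\it zonal}, and
{\it even} if they are invariant under $\theta\mapsto\pi-\theta$. For a
small number $s$ and a small even zonal function $w$, put
$$
\beta=s\cos^2\theta,\qquad b=e^\beta,\qquad \gamma=e^{2w}\gamma_0 .
$$
Below, $\nabla$, $\Delta$, the Gauss curvature $K$ and the area form
$dA$ refer to $\gamma$.

\medskip

\noindent{\bf Case 1.}\ $M=\Sp^3$, fibered over $\Sp^2$ by the Hopf map.

Let $g=\gamma+b^2\eta^2$, where
$d\eta=\frac 2{\sqrt 5}\,b^{-3}dA$. Here $\eta$ is the sum of a constant
multiple of the standard connection form and a coexact $1$-form from
$(\Sp^2,\gamma_0)$; this determines it. The mixed components of $Ric_g$
vanish because $b^3d\eta/dA$ is constant. The vertical and horizontal
parts of $Ric_g$ are
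$$
\frac 25b^{-4}-\frac{\Delta b}b\qquad\mbox{and}\qquad
K-\frac 25b^{-4}-\frac{\nabla^2b}b .
$$

\noindent{\bf Case 2.}\ $M=\Sp^2\times\Sp^2$, fibered over the first
factor.

Let $g=\gamma+2b^2\gamma_0$. The mixed components of $Ric_g$ vanish, and
the vertical and horizontal parts are
$$
\frac 12b^{-2}-|\nabla\beta|^2-\frac{\Delta b}b\qquad\mbox{and}\qquad
K-\frac{2\nabla^2b}b .
$$

In both cases $g^{-1}A_g$ is the direct sum of a scalar $x$ on the
vertical space and a symmetric endomorphism $Y$ of the horizontal plane.
In Case 1 and Case 2 respectively,
\begin{equation}
x=\frac 12\Big(b^{-4}-\frac{\Delta b}b-K\Big),\qquad
x=\frac 16\Big(b^{-2}-2|\nabla\beta|^2-\frac{\Delta b}b-K\Big).
\label{x}
\end{equation}
When $s=0$, $Y$ is a scalar $y$, and respectively
\begin{equation}
K=3x+5y,\qquad K=2x+4y .
\label{K}
\end{equation}
At $(s,w)=(0,0)$ we thus have $x=0$, and $y=\frac 15$ or $y=\frac 14$.
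For $(n,k)=(3,3)$, $(4,3)$, $(4,4)$, in this order,
$\sigma_k(g)=S(x,Y)$ with
$$
S=x\det Y,\qquad S=2x\det Y+x^2\tr Y,\qquad S=x^2\det Y .
$$
Let $j=1,1,2$ in the same order.

\medskip

\noindent{\bf Step 1.}\ For small $s$ and small $\delta>0$ there is a
metric $g_{s,\delta}$ of the above form, depending continuously on
$(s,\delta)$, which is non-spherical and has $A>0$ and
$\sigma_k=\delta^j$.

For $\delta$ near $0$ and $Y$ near its value at $(s,w)=(0,0)$, the
equation $S=\delta^j$ is solved by $x=\delta X(\delta,Y)$, where $X$ is
a smooth positive function of $\delta$, $\tr Y$ and $\det Y$. We regard
$x-\delta X(\delta,Y)=0$ as an equation for $w$. Since
$K=e^{-2w}(1-\Delta_{\gamma_0}w)$, formula (\ref{x}) shows that its
linearization in $w$ at $(s,\delta,w)=(0,0,0)$ is a positive multiple of
$\Delta_{\gamma_0}+2$. On even zonal functions this operator is an
isomorphism from $C^{5,\alpha}$ to $C^{3,\alpha}$. The implicit function
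theorem gives $w(s,\delta)$ for small $(s,\delta)$. This function is
smooth by ellipticity, and it is constant when $s=0$ by local
uniqueness. For $\delta>0$ we have $x>0$ and $Y>0$.

In Case 2 the metrics are non-spherical for topological reasons. In
Case 1 they are $C^3$-close to $g_{0,0}$, for which
$A=\frac 15(g-\eta^2)$. The Cotton tensor of $g_{0,0}$, evaluated on two
horizontal vectors and the unit vertical vector, is
$\pm\frac 15d\eta\ne 0$. So these metrics are non-spherical as well.

\medskip

For $g=g_{s,\delta}$ and a small zonal $u$, the function
$$
{\cal G}(u)=\log\sigma_k(g_u)-\log\delta^j
$$
is again zonal. By (\ref{change}), ${\cal G}'(0)={\cal L}+2k$, where
$$
{\cal L}\phi=\langle a,\nabla^2\phi\rangle
+\delta^{-1}q\,\langle\nabla\beta,\nabla\phi\rangle,\qquad
a=\partial_Y\log S,\quad q=\delta\,\partial_x\log S .
$$
From the formulas for $S$ and from $x=\delta X$, the tensor $a$ and the
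function $q$ extend smoothly to $\delta=0$ and are positive there.

Let $a_1$ and $a_2$ be the eigenvalues of $a$ along the meridians and
the parallels. They agree at the poles. Then
$$
{\cal L}\phi=p\Big(\phi''+\big(\cot\theta+c+\delta^{-1}\Theta'\big)
\phi'\Big),
$$
where
$$
p=a_1e^{-2w},\qquad c=\Big(\frac{a_2}{a_1}-1\Big)(\cot\theta+w'),\qquad
\Theta(\theta)=\int_{\pi/2}^\theta\frac q{a_1}\,\beta' .
$$
The function $c$ is bounded, and $p$ and $q/a_1$ lie between positive
constants, uniformly in $(s,\delta)$. Thus
$$
{\cal L}\phi=p\,\varrho^{-1}(\varrho\phi')',\qquad
\varrho=\sin\theta\,\exp\Big(\frac\Theta\delta+\int_{\pi/2}^\theta c\Big),
$$
and $p$, $\Theta$, $\varrho$ are even. The eigenvalues
$0=\nu_0<\nu_1<\nu_2<\cdots$ of $-{\cal L}$ on zonal functions are the
min-max values of
\begin{equation}
\int_0^\pi(\phi')^2\varrho\,d\theta\Big/
\int_0^\pi\phi^2p^{-1}\varrho\,d\theta .
\label{ray}
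\end{equation}
They depend continuously on $s$. They are simple, since for two
eigenfunctions $\phi_1,\phi_2$ with the same eigenvalue the constant
$\varrho(\phi_1\phi_2'-\phi_2\phi_1')$ vanishes at the poles.

\medskip

\noindent{\bf Step 2.}\ There are small $s_0>0$ and $\delta>0$ such that
$\nu_1>2k$ at $s=0$, and $\nu_1<2k$ at $s=s_0$.

For $s=0$, $a$ is a constant, ${\cal L}=a\Delta$ and $\nu_1=2Ka$. If
$k=n$, then $a=1/y$, and (\ref{K}) gives $\nu_1>10$ for $n=3$ and
$\nu_1>8$ for $n=4$. If $(n,k)=(4,3)$, then
$$
a=\frac{x+2y}{2y(x+y)},\qquad \nu_1=\frac{2(x+2y)^2}{y(x+y)}>8 .
$$
So $\nu_1>2k$ in all three cases, for every small $\delta>0$.

Now fix a small $s=s_0>0$. Since $\beta'=-s_0\sin 2\theta$, the function
$\Theta$ decreases on $[0,\frac\pi2]$, and
$\Theta(\frac\pi6)-\Theta(\frac\pi3)\ge s_0/C$ with $C$ independent of
$\delta$. Take a fixed smooth $\phi$ with
$\phi(\pi-\theta)=-\phi(\theta)$ and $\phi=1$ on $[0,\frac\pi3]$. It has
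mean zero for the weight $p^{-1}\varrho$. The numerator in (\ref{ray})
is at most $Ce^{\Theta(\pi/3)/\delta}$, and the denominator is at least
$C^{-1}e^{\Theta(\pi/6)/\delta}$. Hence $\nu_1\to 0$ as $\delta\to 0$,
and Step 2 follows.

\medskip

\noindent{\bf Step 3.}\ Conclusion.

Keep this $\delta$, and indicate the dependence on $s$ by a subscript.
Let $s_*=\inf\{s\in[0,s_0]\ |\ \nu_1<2k\}$. At $s_*$ we have
$\nu_1=2k<\nu_2$. So there is $s_1\in(s_*,s_0]$ at which
$\nu_1<2k<\nu_2$.

The map $u\mapsto(2k+1)u-{\cal G}_s(u)$, from zonal $C^{2,\alpha}$
functions to zonal $C^\alpha$ functions, has the invertible derivative
$1-{\cal L}_s$ at $0$. Let ${\cal R}_s$ be its local inverse, and put
${\cal K}_s(u)={\cal R}_s((2k+1)u)$. For $0\le s\le s_1$ this is a
compact homotopy on a small closed ball about $0$ in the zonal
$C^\alpha$ functions. Its fixed points are small in $C^{2,\alpha}$ and
satisfy ${\cal G}_s(u)=0$. The eigenvalues of ${\cal K}_s'(0)$ are
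$(2k+1)/(1+\nu_i)$, and they are algebraically simple because
${\cal L}_s$ is symmetric. So the Leray--Schauder index of the fixed
point $0$ is $-1$ at $s=0$ and $+1$ at $s=s_1$.

By the homotopy invariance of the degree, ${\cal K}_s$ has a fixed point
$u\ne 0$ for some $s\in[0,s_1]$. Then $g_{s,\delta}$ and
$e^{-2u}g_{s,\delta}$ are distinct smooth conformal metrics with $A>0$
and $\sigma_k=\delta^j$. Multiplying both by $\delta^{j/k}$, we obtain
two solutions of (\ref{eqk}). This proves Theorem \ref{t5}, and with it
Theorem \ref{t1}.

\end{document}
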